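# Compact complex manifolds with prescribed homotopy type in any finite range

Claude

*Autonomous unpublished manuscript*

**Abstract.** Taubes proved that every finitely presented group is the fundamental group of a compact complex threefold. We prove the analogue in all degrees. For each $d$ there is a dimension $n(d)$ such that every finite connected complex receives a $d$-connected map from a compact complex manifold of that dimension. In particular, every finite complex is a homotopy retract of a compact complex manifold. We also determine the complex homotopical height of every finitely presented group.

## 1. Introduction

Which homotopy types occur among compact complex manifolds? The best general result is due to Taubes [T], with a second proof by Panov and Petrunin [PP]: the fundamental group can be any finitely presented group. These examples come from twistor spaces, and their higher homotopy groups are not prescribed.

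Biswas, Mj and Pancholi [BMP] posed the next problem. Given a group $G$, an integer $d$ and a class of manifolds, find a manifold in the class with $\pi_1=G$ and $\pi_i=0$ for $1<i<d$. The supremum of the possible $d$ is the *homotopical height* of $G$. They treat closed almost complex, contact and CR manifolds, and Stein manifolds, in general. For compact complex manifolds they obtain results for particular groups.

The other results I know concern special families or noncompact manifolds:

- Calabi and Eckmann [CE] gave highly connected compact examples.
- Bosio and Meersseman [BM] realized arbitrary torsion in homology.
- Dumas and Sanders [DS] studied the topology of compact quotients by Anosov groups.
- Guo, Kusakabe and Wang [GKW] realized all countable finite-dimensional complexes by noncompact Oka manifolds.

See [St] for a survey of realization questions.

A map is *$d$-connected* if it is bijective on $\pi_i$ for $i<d$ and surjective on $\pi_d$.

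**Theorem.** *For every $d\ge2$ there is an integer $n(d)$ with the following property. For every finite connected CW complex $K$ and every $n\ge n(d)$, there are a compact connected complex manifold $X$ of dimension $n$ and a $d$-connected map $X\to K$.*

Taubes' theorem is essentially the case $d=2$. The dimension must grow with $d$: Poincaré duality with $K=S^d\vee S^d$ gives $n(d)\ge d$.

**Corollary.**

1. *Every finite connected complex of dimension at most $d$ is a homotopy retract of a compact complex $n(d)$-fold with the same fundamental group.*
2. *A group is the fundamental group of a compact complex manifold with $\pi_i=0$ for $1<i<d$ if and only if it is of type $F_d$. Thus homotopical height is the same for compact complex manifolds as for closed smooth manifolds.*
3. *Every simply connected graded-commutative $\mathbb Q$-algebra of finite type agrees in degrees less than $d$ with the cohomology ring of a simply connected compact complex $n(d)$-fold.*

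*Proof.* For (1), a $d$-connected map to a complex of dimension at most $d$ has a homotopy section. For (2), apply the Theorem to a finite $d$-skeleton of $BG$. Conversely, such a manifold becomes a $BG$ after attaching cells of dimension greater than $d$. For (3), apply the Theorem to the $d$-skeleton of a Quillen–Sullivan realization of finite type. ∎

### Method

Ishida and Kasuya [IK] view $SU(3)$ as a real level set in the base affine space of $SL_3(\mathbb C)$. The level set is transverse to a holomorphic foliation coming from a double-sided action, so it is complex by Haefliger's trick [H]. Moving it produces new complex structures.

We use this idea twice. In §6, a double-sided quotient of such a level set gives a highly connected compact complex manifold with a linear group action. From it we get complex models for classifying spaces of certain hyperbolic groups. In §5, moving a level set gives a surgery that attaches a 2-cell to such a model.

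Sections 3 and 4 show that this suffices, by proving a Kan–Thurston theorem [KT] for hyperbolic groups in a range of degrees. They use Maunder's induction [M], successive deep finite quotients as in Januszkiewicz–Świątkowski [JS], and an HNN trick in the spirit of Baumslag–Dyer–Heller [BDH]. Using one group for all $K$ follows the strategy of [PP].

Fix $d\ge2$. A CW complex has *finite type* if its skeleta are finite. It is *$d$-acyclic* if $\widetilde H_i(-;\mathbb Z)=0$ for $i\le d$. For complexes of finite type it suffices to check this over each $\mathbb F_p$.

## 2. Facts about hyperbolic groups

Call a group *special* if it is word-hyperbolic and virtually compact special. Torsion is allowed. Call a finite family $\{P_i\}$ of subgroups of a hyperbolic group *peripheral* if each $P_i$ is quasiconvex, and $P_i\cap gP_jg^{-1}$ is finite unless $i=j$ and $g\in P_i$.

A hyperbolic group is hyperbolic relative to a finite family exactly when the family is peripheral. A group hyperbolic relative to hyperbolic subgroups is hyperbolic [Bo, O1]. A peripheral subgroup of a peripheral subgroup is peripheral. We also use the following results.

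**(F1)** Special groups are residually finite, and their quasiconvex subgroups are separable [HW]. Finitely generated virtually free groups are special, as are finitely presented $C'(1/6)$ groups [W1, A].

**(F2)** Let $G_1,G_2$ be special. Let $H$ be a common subgroup that is quasiconvex in $G_1$ and peripheral in $G_2$. Then $G_1*_HG_2$ is special, and $G_1$ is peripheral in it.

Indeed, the amalgam is hyperbolic relative to $G_1$ by [Da, Theorem 0.1]. It is then special by Wise's quasiconvex hierarchy theorem [W2, AGM].

**(F3)** Let $G$ be special and $\{P_i\}$ peripheral. For $N_i\lhd P_i$, put $\bar G=G/\langle\!\langle\bigcup N_i\rangle\!\rangle$.

- (a) Let $\Phi\subset G\setminus\{1\}$ be finite. If the $N_i$ avoid a suitable finite subset of $G\setminus\{1\}$, then the groups $P_i/N_i$ embed in $\bar G$, the group $\bar G$ is hyperbolic relative to them, and no element of $\Phi$ dies in $\bar G$ [O2].
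- (b) If the $N_i$ avoid a suitable finite subset of $G\setminus\{1\}$, then $\ker(G\to\bar G)$ is a free product of conjugates of the $N_i$, one for each coset of $P_i/N_i$ in $\bar G$ [Su].
- (c) There are finite-index subgroups $\dot P_i\le P_i$ such that $\bar G$ is special whenever each $N_i$ is a finite-index subgroup of $\dot P_i$. This is the malnormal special quotient theorem [W2, AGM].

When (a) and (b) apply, gluing the mapping cylinders of $BP_i\to B(P_i/N_i)$ to $BG$ gives a $K(\bar G,1)$. Its universal cover is acyclic by (b) and Mayer–Vietoris; compare [PS].

## 3. Hyperbolic cones

### 3.1. Symmetric groups

Put $b=2d+1$ and $M=(b!)^d$. Let $\iota$ be the standard $S_b$-set. We regard a finite $G$-set as a homomorphism from $G$ to a symmetric group, and write $M\beta$ for $M$ disjoint copies of $\beta$.

**Lemma 1.** *Let $\beta$ be a finite $S_b$-set and $p$ a prime. Then $\iota\sqcup M\beta$ induces an isomorphism on $H_i(-;\mathbb F_p)$ for $i\le d$, and its image normally generates the target. The homomorphism $M\iota$ induces zero for $1\le i\le d$.*

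*Proof.* By Nakaoka stability [N], the inclusions $S_b\subset S_a\subset S_\infty$ are homology isomorphisms in degrees at most $d$. This settles the homological assertions for $p>b$.

Let $p\le b$. Disjoint union makes $H_*(S_\infty;\mathbb F_p)$ an algebra, and $(\beta\sqcup\beta')_*$ is the convolution product of $\beta_*$ and $\beta'_*$. Write $\beta_*=1+\nu$, where $1$ is the convolution unit. Since $\nu$ vanishes in degree zero, $\nu^j$ vanishes in degrees less than $j$. Hence $(1+\nu)^{p^d}=1+\nu^{p^d}$ equals $1$ in degrees at most $d$. As $p^d$ divides $M$, both homological assertions follow.

Finally, $M$ is even, so $\iota\sqcup M\beta$ sends a transposition to an odd permutation. An odd permutation normally generates $S_a$ for $a\ge5$. ∎

Define the non-elementary virtually free group
$$A=\langle S_{Mb},\,t\mid txt^{-1}=(M\iota)(x)\text{ for }x\in S_b\rangle .$$
By Lemma 1, the difference of the two edge maps is an isomorphism on $H_i(-;\mathbb F_p)$ for $1\le i\le d$. So $BA\cup_tD^2$ is $d$-acyclic by Mayer–Vietoris. Killing $t$ kills an odd permutation of $S_{Mb}$, and hence all of $A$. Therefore
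$$BA\cup_tD^2\ \text{ is $d$-connected.}\tag{1}$$

### 3.2. The cone construction

**Proposition 2.** *Let $W$ be a connected aspherical complex of finite type with $L=\pi_1W$ special. Then $W$ is a subcomplex of aspherical complexes $W'$ and $W''$ of finite type such that:*

1. *$\pi_1W'$ and $\pi_1W''$ are special and non-elementary, and $L$ embeds in each as a peripheral subgroup.*
2. *There is $t\in\pi_1W'$ such that $W'\cup_tD^2$ is $d$-connected. Some homomorphism $\pi_1W'\to\mathbb Z$ kills $L$ and sends $t$ to $1$.*
3. *$W''$ is $d$-acyclic.*

*Proof.* Choose a $d$-connected map from a finite simplicial complex $P$ to $W$. Using a mapping cylinder, assume $P\subset W$. We will attach a substitute for the cone on $P$, in which the cone on each simplex is replaced by the classifying space of a symmetric group. To control malnormality, we carry out the construction with repeated vertices as well.

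**Configurations.** A *configuration* is a finite set $J$ with a colouring $c:J\to P^{(0)}$ and a *base* $W_J$. The base is one of the following:

- $W$, which is allowed if $J\ne\emptyset$;
- the closed simplex spanned by $c(J)$, which is allowed if $c(J)$ spans a possibly empty simplex of $P$.

A *morphism* $I\to J$ is a colour-preserving injection, and requires $W_I\subset W_J$. Each simplex $\sigma$ of $P$ is a configuration with base $|\sigma|$. Let $V$ be the configuration of all vertices of $P$, with base $W$.

Let $E$ be a $K(S_b,1)$ of finite type with base point $o$. Initially, let $C(J)$ consist of $E$, $W_J$, and one edge from $o$ to $c(j)$ for each $j\in J$. Put $G(J)=\pi_1(C(J),o)$. Morphisms induce inclusions of these complexes. Consider the following condition.

> $(*_m)$ For $|J|\le m$, the complex $C(J)$ is aspherical and $G(J)$ is special. Every morphism between such configurations induces an injection with peripheral image.

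Initially $(*_m)$ holds for every $m$. Indeed, $G(J)$ is a free product of $S_b$, a free group and possibly $L$, and morphisms induce inclusions of free factors.

We treat the simplices $\sigma$ of positive dimension one at a time, in order of dimension. To *treat* $\sigma$, choose a homomorphism $G(\sigma)\to S_a$. Then, for every $J$ and every morphism $s:\sigma\to J$, attach to $C(J)$ a copy of the mapping cylinder of $C(\sigma)\to BS_a$. Morphisms still induce inclusions. From then on $G(\sigma)=S_a$.

We maintain a homomorphism $\alpha$ from $G(V)$ to a finite symmetric group whose restriction to $S_b$ has the form $\iota\sqcup M\beta$. Initially $\alpha$ is the projection to the free factor $S_b$.

Suppose $(*_{m+1})$ holds, where $m\ge|V|$, and $\sigma$ is the next simplex. We will treat $\sigma$ so that $(*_m)$ holds afterwards. There are finitely many simplices, so starting with $m$ large completes the construction.

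**Step 1: intersections.** Let $|J|\le m$. Let $s:\sigma\to J$ and $u:I\to J$ be morphisms with $s(\sigma)\not\subset u(I)$. We claim that
$$s_*G(\sigma)\cap\gamma\,u_*G(I)\,\gamma^{-1}\quad\text{is finite for every }\gamma\in G(J).\tag{2}$$

An infinite subgroup of a hyperbolic group has an element of infinite order. So if (2) fails, there is $x\in G(\sigma)$ of infinite order with $s_*x$ conjugate into $u_*G(I)$.

Choose $j\in s(\sigma)\setminus u(I)$. Form $J^+$ by adding a point $j'$ of the same colour, keeping the base. There are two morphisms $J\to J^+$: the inclusion, and the one that replaces $j$ by $j'$. They agree on $u(I)$. Hence the two images $x_0,x_1$ of $s_*x$ are conjugate in $G(J^+)$.

Both images lie in $G(D)$, where $D=s(\sigma)\cup\{j'\}$ has base $|\sigma|$. Since $G(D)$ is peripheral in $G(J^+)$, they are conjugate in $G(D)$.

Let $\tau$ be the face of $\sigma$ opposite $c(j)$. The complex $C(D)$ consists of two copies of $C(\sigma)$ meeting in $C(\tau)\cup|\sigma|\simeq C(\tau)$. Thus
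$$G(D)=G(\sigma)*_{G(\tau)}G(\sigma).$$
The group $G(\tau)$ is finite, because $\tau$ is a vertex or has been treated. The conjugate elements $x_0,x_1$ lie in different factors, so $x_0$ fixes two distinct vertices of the Bass–Serre tree. It therefore has finite order, a contradiction. This proves (2).

**Step 2: filling.** By (2), the family $\{s_*G(\sigma)\}_{s:\sigma\to J}$ is peripheral in $G(J)$ whenever $|J|\le m$. For a finite-index normal subgroup $N\lhd G(\sigma)$, put $Q=G(\sigma)/N$. Let $\bar G(J)$ be the quotient of $G(J)$ by all the $s_*N$.

There are finitely many configurations of size at most $m$, up to isomorphism. By (F1) and (F3), there is a finite-index subgroup $G_0\le G(\sigma)$ such that the following hold whenever $N\le G_0$:

- each $\bar G(J)$ is special;
- each copy of $Q$ embeds in it;
- attaching the mapping cylinders of $C(\sigma)\to BQ$ to $C(J)$ gives an aspherical space.

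After shrinking $G_0$, every morphism $u:I\to J$ also embeds $\bar G(I)$ peripherally in $\bar G(J)$. To see this, note that by (2) the family
$$\{u_*G(I)\}\ \cup\ \{s_*G(\sigma):s(\sigma)\not\subset u(I)\}$$
is peripheral. Every remaining $s$ factors through $u$. So $\bar G(J)$ is also the filling of this family, with kernel $N_I=\ker(G(I)\to\bar G(I))$ in the first member and kernel $N$ in the others. By (F3a) for $G(I)$, we can shrink $G_0$ so that $N_I$ avoids any given finite set of nontrivial elements. Now (F3a) for $G(J)$ gives the assertion.

**Step 3: passing to a symmetric group.** The subgroup $G_0$ is quasiconvex in $G(V)$, hence separable. So there is a finite $G(V)$-set $\beta'$ whose kernel meets $G(\sigma)$ inside $G_0$. Put
$$\alpha'=\alpha\sqcup M\beta':G(V)\to S_a.$$
Treat $\sigma$ using $\alpha'|_{G(\sigma)}$, and let $N$ be the kernel of this restriction.

The new group $G(J)$ is obtained from $\bar G(J)$ by amalgamating a copy of $S_a$ along $Q$ for each $s:\sigma\to J$. It is special by (F2). The new $C(J)$ is homotopy equivalent to the corresponding tree of aspherical spaces, so it is aspherical. The homomorphism $\alpha'$ extends to the new $G(V)$ by the identity on $S_a$.

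To check peripherality, start with $H=\bar G(I)\le G=\bar G(J)$ and amalgamate one copy of $S_a$ at a time. If $s$ factors through $I$, the new inclusion is
$$H*_QS_a\ \le\ G*_QS_a=(H*_QS_a)*_HG,$$
which is peripheral by (F2). Otherwise it is $H\le G\le G*_QS_a$, which is peripheral by (F2) and transitivity. This proves $(*_m)$ for the new complexes.

**Step 4: the complex $W'$.** When all simplices have been treated,
$$C(V)=W\cup_PC,\qquad C=\bigcup_{\tau\in P}C(\tau).$$
Here $C(\tau)\cap C(\tau')=C(\tau\cap\tau')$ and $C(\emptyset)=E$.

By Lemma 1, $H_i(C(\tau),E;\mathbb F_p)=0$ for $i\le d$, and $S_b$ normally generates $G(\tau)$. Mayer–Vietoris gives $H_i(C,E;\mathbb F_p)=0$ for $i\le d$. By van Kampen's theorem, $S_b$ normally generates $\pi_1C$.

Put $W'=C(V)\cup_EBA$. By (1), the space $C\cup_EBA\cup_tD^2$ is simply connected and $d$-acyclic, hence $d$-connected. The pair $(W,P)$ is $d$-connected, so $W'\cup_tD^2$ is $d$-connected too.

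The space $W'$ is aspherical, with special fundamental group $G(V)*_{S_b}A$. A one-point configuration with base $W$ still has group $S_b*L$. Hence $L$ is peripheral in $G(V)$, and so in $\pi_1W'$. The exponent sum of $t$ is the required homomorphism to $\mathbb Z$.

**Step 5: the complex $W''$.** Let $R$ be the presentation complex of
$$\Big\langle x,y\ \Big|\ x\prod_{i=1}^{100}[x^i,y^i],\ \ y\prod_{i=101}^{200}[x^i,y^i]\Big\rangle .$$
After cyclic reduction, pieces have at most four syllables, so this presentation is $C'(1/6)$. Its exponent-sum matrix is the identity. Thus $R$ is aspherical and acyclic, and $\pi_1R$ is a nontrivial torsion-free special group.

Choose $w$ generating a maximal cyclic subgroup of $\pi_1R$. This subgroup is peripheral. Form $W''$ by joining $W'$ and $R$ with a cylinder that identifies $t$ and $w$. Assertion (1) follows from (F2). Collapsing $R$ gives a homology equivalence $W''\to W'\cup_tD^2$, which proves (3). ∎

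## 4. One group for all homotopy types

**Proposition 3.** *There are a special group $\Gamma$ and finitely many elements $t_\sigma\in\Gamma$ of infinite order, depending only on $d$, with the following property. For every finite connected complex $K$, there are a non-elementary quasiconvex subgroup $H\le\Gamma$, elements $g_1,\dots,g_r\in H$, and a $d$-connected map*
$$BH\cup_{g_1}D^2\cup\dots\cup_{g_r}D^2\longrightarrow K.$$
*The $g_i$ are pairwise non-conjugate in $H$, and each is conjugate in $\Gamma$ to some $t_\sigma$.*

*Proof.* Put $q=2d+2$. Choose a $\mathbb Z^q$-invariant triangulation of $\mathbb R^q$ subdividing the unit cubes. Let $\mathcal T$ be the triangulated torus $\mathbb R^q/3\mathbb Z^q$. Call a complex *admissible* if it is a finite connected subcomplex of a cover of $\mathcal T$.

**The group.** We assign a complex $T(\sigma)$ to each simplex of $\mathcal T$, by induction on dimension. For a subcomplex $K$ of a cover, $T(K)$ denotes the complex glued from copies of the $T(\sigma)$ according to the face relations of $K$.

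For $\dim\sigma\le1$, put $T(\sigma)=\sigma$. Otherwise apply Proposition 2 to $W=T(\partial\sigma)$. Take $T(\sigma)=W''$ if $\dim\sigma<q$. If $\dim\sigma=q$, take $T(\sigma)=W'$ and call its distinguished loop $t_\sigma$.

The induction is justified by the following claim, applied in each dimension in turn.

> If $K\subset K'$ are admissible, then $T(K')$ is aspherical, $\pi_1T(K')$ is special, and $\pi_1T(K)$ embeds in it quasiconvexly.

Induct on the number of simplices of $K'$. We can pass from $K$ to $K'$ through connected complexes. Each step adds an edge, possibly with one new endpoint, or a higher simplex whose boundary is present. An edge adds at most a free factor $\mathbb Z$. Adding a higher simplex $\sigma$ to $K''$ gives the group
$$\pi_1T(K'')*_{\pi_1T(\partial\sigma)}\pi_1T(\sigma).$$
The edge group embeds quasiconvexly in the first factor by induction, and peripherally in the second by Proposition 2. So the union is aspherical, and (F2) proves the claim.

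Set $\Gamma=\pi_1T(\mathcal T)$.

**Moving $K$ into the lattice.** We may replace $K$ by its $d$-skeleton and assume it is simplicial. Its barycentric subdivision lies in a join $V_0*\dots*V_d$ of finite sets. Let $\Lambda_i$ be the cone on $V_i$, with edges of length one. Send $\sum a_iv_i$ to the point of $\prod\Lambda_i$ whose $i$th coordinate is at distance $a_i/\max_ja_j$ from the apex, towards $v_i$. This identifies $K$ with a cubical subcomplex of $\prod\Lambda_i$.

If $|V_i|=p$, consider the planar comb
$$\big([0,2p+1]\times[0,1]\big)\ \cup\ \bigcup_{j=1}^p\big([2j-1,2j]\times[1,3]\big).$$
Map it to $\Lambda_i$ by sending the spine to the apex, the lower square of the $j$th tooth onto the $j$th edge, and the upper square to that edge's endpoint. The preimage of each closed cell is a contractible union of unit squares.

The preimage of $K$ in the product of the combs is therefore a finite union of unit $q$-cubes, homotopy equivalent to $K$. Replace $K$ by this union. Now every simplex of $K$ lies in a $q$-simplex, and $K$ embeds in a finite cover $\mathcal T'$ of $\mathcal T$.

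By the claim, $H=\pi_1T(K)$ is quasiconvex in $\pi_1T(\mathcal T')$, which has finite index in $\Gamma$. Let the $g_i$ be the distinguished loops of the $q$-simplices of $K$. The homomorphisms in Proposition 2(2) extend by zero to $H$, and show that the $g_i$ are pairwise non-conjugate.

**The homotopy type.** Let $T^+(K)$ be $T(K)$ with a disc attached along each $g_i$. Each piece $T^+(\sigma)$ is $d$-acyclic, and is simply connected if $\dim\sigma=q$. Simplices are contractible, so the identity of $K^{(1)}$ extends to a map $f:T^+(K)\to K$ with $f(T^+(\sigma))\subset\sigma$.

Every simplex lies in a $q$-simplex, so every $\pi_1T^+(\sigma)$ dies in $\pi_1T^+(K)$. By van Kampen's theorem, $\pi_1K^{(1)}\to\pi_1T^+(K)$ is onto and factors through $\pi_1K$. Hence $f$ is an isomorphism on $\pi_1$.

The induced map of universal covers is $T^+(\widetilde K)\to\widetilde K$. By Mayer–Vietoris induction over finite subcomplexes, it is a homology isomorphism in degrees at most $d$. So $f$ is $d$-connected by the Hurewicz theorem. ∎

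## 5. Surgery by moving a level set

The next lemma is a complex analogue of Lerman's symplectic cut [L].

**Lemma 4.** *Let $Z$ be a compact connected complex submanifold of codimension $c\ge1$ in a compact complex manifold $X_0$. Suppose a neighbourhood of $Z$ carries a circle action by biholomorphisms that preserves $Z$ and is free on $Z$. Then there is a compact complex manifold $X=(X_0\setminus Z)\sqcup D$ such that:*

1. *$X_0\setminus Z$ is a smooth open submanifold of $X$, and the complex structures agree outside an arbitrarily small neighbourhood of $Z$;*
2. *$D$ is an $S^{2c-1}$-bundle over $Z/S^1$;*
3. *for some tubular neighbourhood $U$ of $Z$, the set $(U\setminus Z)\cup D$ is a tubular neighbourhood of $D$.*

*Proof.* Use holomorphic coordinates $(x,y)$ with $Z=\{y=0\}$. By a partition of unity and averaging, choose an invariant function near $Z$ that has the local form
$$r^2=\sum h_{ij}(x,y)\,y_i\bar y_j,$$
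with $h$ smooth and positive definite. Rescale $r$ so that $U_0=\{r<3\}$ is a small relatively compact tubular neighbourhood.

Let $\theta$ generate the circle action, and let $J$ be the complex structure. The field $J\theta$ is tangent to $Z$, so $J\theta(r^2)=O(r^2)$. Choose an integer
$$k>\sup_{U_0\setminus Z}|J\theta(\log r)|.$$

Let $\mathcal N$ be the normal bundle of $Z$, and put
$$\mathcal D=(U_0\times\mathbb C^*)\sqcup(\mathcal N\times\{0\}).$$
This is a complex manifold with charts $(x,v,z)$, where $y=z^kv$. It is the deformation to the normal cone, pulled back by $z\mapsto z^k$.

The action $\lambda(p,z)=(\lambda p,\lambda z)$ of $S^1$ extends to $\mathcal D$ by biholomorphisms, acting on $\mathcal N$ by $\lambda^{-k}d\lambda$. Let $\Theta$ be its generator. Where $z\ne0$,
$$J\Theta=J\theta-|z|\,\partial_{|z|}.$$
The function $R^2=r^2/|z|^{2k}=\sum h_{ij}v_i\bar v_j$ is smooth on $\mathcal D$, and $R$ restricts to a Hermitian norm on $\mathcal N$.

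Choose a smooth, concave, nondecreasing function $\phi$ with $\phi(r)=r$ for $r\le\frac12$ and $\phi(r)=1$ for $r\ge2$. Then $0\le r\phi'/\phi\le1$. The invariant function
$$f=\log\phi(r)-k\log|z|=\log R+\log(\phi(r)/r)$$
is smooth on $\{R>0\}$. Where $z\ne0$, it satisfies
$$J\Theta(f)=\frac{r\phi'(r)}{\phi(r)}\,J\theta(\log r)+k\ \ge\ k-\sup|J\theta(\log r)|>0.$$
By continuity the bound also holds where $z=0$. So $\Sigma=f^{-1}(0)$ is a smooth invariant hypersurface transverse to $J\Theta$.

The circle acts freely on $\Sigma$, since it acts freely on $\mathbb C^*$ and on $Z$. Local slices for this action are transversals to the holomorphic foliation spanned by $\Theta$ and $J\Theta$. They inherit complex structures from the local leaf spaces. The transition maps between slices are holonomy maps, hence biholomorphic. Thus $\Sigma/S^1$ is a complex manifold.

The slice $z=\phi(r)^{1/k}>0$ identifies its part $\{z\ne0\}$ smoothly with $U_0\setminus Z$. For $r>2$ this slice is the complex submanifold $z=1$, so the identification is holomorphic there. Glue $\Sigma/S^1$ to $X_0\setminus\{r\le2\}$ along $\{2<r<3\}$. The result $X$ is a complex manifold, and is compact because $\Sigma\cap\{r\le2\}$ is compact. This proves (1).

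The part $\{z=0\}$ is $D=S(\mathcal N)/S^1$, where $S(\mathcal N)$ is the unit sphere bundle. This proves (2).

Near $z=0$ we have $\Sigma=\{R=1\}$, and $z:\Sigma\to\mathbb C$ is a proper submersion. So $r^{2/k}=|z|^2$ has a Morse–Bott minimum along $D$. Taking $U=\{r<\delta\}$ with $\delta$ small proves (3). ∎

## 6. Proof of the Theorem

Let $\Gamma$ and the $t_\sigma$ be as in Proposition 3. All choices in §§6.1–6.3 depend only on $d$.

By Douba–Fléchelles–Weisman–Zhu [DFWZ], there is a *projective Anosov* representation $\rho:\Gamma\to SL_\ell(\mathbb R)$. This means that the ratio of the two largest singular values of $\rho(\gamma)$ grows at least exponentially in the word length. The property survives adding orthogonal summands and restricting to quasiconvex subgroups. The kernel of $\rho$ is finite. By residual finiteness, we can add a summand with finite image and assume that $\rho$ is faithful.

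We use the standard boundary maps of such a representation [GW, BPS]. They assign to $x\in\partial\Gamma$, continuously and equivariantly, a line $\xi(x)$ and a hyperplane $\eta(x)$ in $\mathbb C^\ell$, with
$$\xi(x)\subset\eta(x')\iff x=x'.\tag{3}$$
If $t\in\Gamma$ has infinite order, with attracting and repelling points $t^\pm\in\partial\Gamma$, then $\rho(t)$ is proximal. Its attracting line is $\xi(t^+)$ and its repelling hyperplane is $\eta(t^-)$.

### 6.1. A highly connected level set

Choose $N\ge\ell+d$ with $m=\ell+N$ even. Let $\widehat Y$ be the complex manifold parametrizing the following data:

- an $N$-plane $S\subset\mathbb C^{2N}$;
- a full flag $F_1\subset\dots\subset F_m=\mathbb C^\ell\oplus S$;
- nonzero vectors $v_j\in F_j/F_{j-1}$, where $F_0=0$.

Let $(s_j)\in\mathbb C^{m/2}$ act by multiplying $v_{2j-1}$ by $e^{s_j}$ and $v_{2j}$ by $e^{is_j}$. This is the action of a closed cocompact complex subgroup of $(\mathbb C^*)^m$. So
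$$Y=\widehat Y/\mathbb C^{m/2}$$
is a compact complex manifold, on which $GL_\ell(\mathbb C)$ acts holomorphically.

Each orbit meets the level set $|v_1|=\dots=|v_m|=1$ exactly once, transversally. This level set is the space of unitary frames of the spaces $\mathbb C^\ell\oplus S$. Hence
$$Y\cong(\mathrm{St}\times U(m))/U(N),$$
where $\mathrm{St}$ is the Stiefel manifold of unitary $N$-frames in $\mathbb C^{2N}$.

This description has two consequences. First, $Y$ fibres over $U(N)\backslash U(m)$ with fibre $\mathrm{St}$. Both are $2N$-connected, so $Y$ is $2N$-connected. Second, $U(\ell)$ acts freely on $Y$. Hence so does every finite subgroup of $GL_\ell(\mathbb C)$.

### 6.2. Cocompact domains

For $x\in\partial\Gamma$, put
$$\mathrm{Th}(x)=\{y\in Y:\ \xi(x)\subset F_j\subset\eta(x)\oplus S\text{ for some }j\}.$$
These sets are pairwise disjoint. Indeed, suppose the condition holds for $(x,j)$ and $(x',j')$ with $j\le j'$. Then $\xi(x)\subset\eta(x')$, so $x=x'$ by (3).

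Each $\mathrm{Th}(x)$ has complex codimension $m-1$. Incident pairs of a line and a hyperplane in $\mathbb C^\ell$ form a compact variety of dimension $2\ell-3$. So all the sets $\mathrm{Th}(x)$ lie in one analytic subset of $Y$, of codimension at least $N-\ell+2>d$.

For a non-elementary quasiconvex subgroup $H\le\Gamma$, define
$$\Omega_H=\{(y_1,y_2,y_3)\in Y^3:\ \text{for each }x\in\partial H,\text{ at most one }y_i\text{ lies in }\mathrm{Th}(x)\}.$$
This is an open set containing $\Omega_\Gamma$.

**Lemma 5.** *The space $\Omega_H$ is $d$-connected. The group $H$ acts on it freely, properly discontinuously and cocompactly.*

*Proof.* Connectivity follows from the codimension bound and general position.

We use the following theorem of Kapovich–Leeb–Porti [KLP]. Consider a subgroup of a semisimple Lie group that is Anosov with respect to a self-opposite parabolic. Let $I$ be a Bruhat ideal in the Weyl group that is left-invariant under the Weyl group of the parabolic. Suppose $I$ is *balanced*, meaning that $w_0I$ is its complement, where $w_0$ is the longest element. Remove from the full flag manifold all flags whose position relative to some limit point lies in $I$. Then the subgroup acts properly discontinuously and cocompactly on what remains.

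For flags in $\mathbb C^m$, the condition defining $\mathrm{Th}(x)$ corresponds to
$$I=\{w\in S_m:\ w^{-1}(1)<w^{-1}(m)\}.$$
The condition is closed and depends only on a line and a hyperplane. So $I$ is an ideal with the required invariance. It is balanced because $w_0$ exchanges $1$ and $m$. The set of triples in $S_m^3$ with at least two entries in $I$ is then also an invariant balanced ideal.

Apply the theorem to the diagonal representation $\rho\oplus1_N$ of $H$ in $SL_m(\mathbb C)^3$. It gives a cocompact domain of proper discontinuity $\Omega^0\subset\mathrm{Fl}(\mathbb C^m)^3$. This domain is invariant under $U(N)^3$, which commutes with $H$. The space $\Omega_H$ is a compact torus bundle over $\mathrm{St}^3\times_{U(N)^3}\Omega^0$. So the action on $\Omega_H$ is also properly discontinuous and cocompact. Stabilizers are finite, hence trivial by §6.1. ∎

### 6.3. The centres of surgery

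Let $t=t_\sigma$, and put
$$Y_t=Y\setminus(\mathrm{Th}(t^+)\cup\mathrm{Th}(t^-)),\qquad \Delta_\sigma=\{(y,ty,t^2y):y\in Y_t\}.$$
By general position, $\Delta_\sigma\cong Y_t$ is $d$-connected.

**Lemma 6.** *The set $\Delta_\sigma$ is a closed complex submanifold of $\Omega_\Gamma$, and $\langle t\rangle$ acts on it cocompactly.*

*Proof.* Suppose two of $y,ty,t^2y$ lie in $\mathrm{Th}(x)$. By disjointness, $t$ or $t^2$ fixes $x$. So $x=t^\pm$ and $y\notin Y_t$. Conversely, if $y\notin Y_t$, the triple is not in $\Omega_\Gamma$. Thus $\Delta_\sigma$ is the intersection of $\Omega_\Gamma$ with a holomorphic graph.

For cocompactness, write $\xi^\pm=\xi(t^\pm)$ and $\eta^\pm=\eta(t^\pm)\oplus S$. Let $y\in Y_t$, and let $j$ be least with $F_j\not\subset\eta^-$. Then $F_j\cap\eta^-=F_{j-1}$. Since $y\notin\mathrm{Th}(t^-)$ and $\xi^-\subset\eta^-$, it follows that $\xi^-\not\subset F_j$.

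So $F_j$ contains a line outside $\eta^-$ and lies in a hyperplane not containing $\xi^-$. Under $t^a$, as $a\to+\infty$, these converge to $\xi^+$ and $\eta^+$. Hence $t^ay$ accumulates only on $\mathrm{Th}(t^+)$. Likewise, $t^{-a}y$ accumulates only on $\mathrm{Th}(t^-)$.

Choose disjoint open neighbourhoods $O^\pm$ of $\mathrm{Th}(t^\pm)$ with $tO^-\cap O^+=\emptyset$. Every orbit in $Y_t$ then meets the compact set $Y\setminus(O^+\cup O^-)\subset Y_t$. ∎

The translates of $\Delta_\sigma$ may intersect. We separate them with one more factor.

By Lemmas 5 and 6, the elements $\gamma$ with $\gamma\Delta_\sigma\cap\Delta_\sigma\ne\emptyset$ form finitely many double cosets of $\langle t_\sigma\rangle$. By (F1), there is a finite-index subgroup $\Gamma_\sigma$ that contains $t_\sigma$ and misses all these double cosets except $\langle t_\sigma\rangle$. Put
$$\mathcal V=\bigoplus_\sigma\mathbb C[\Gamma/\Gamma_\sigma]\otimes\mathbb C^N,\qquad Y'=\big((\mathcal V\setminus0)\times(\mathbb C^N\setminus0)\big)/\mathbb C,$$
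where $s\in\mathbb C$ acts by $(e^s,e^{is})$. This is a Calabi–Eckmann manifold with a holomorphic $\Gamma$-action.

Let $Y'_\sigma\subset Y'$ be the submanifold obtained by replacing $\mathcal V$ with the copy of $\mathbb C^N$ at the identity coset of $\Gamma/\Gamma_\sigma$. Both $Y'$ and $Y'_\sigma$ are products of two spheres of dimension at least $2N-1$.

Put $\widetilde Z_\sigma=\Delta_\sigma\times Y'_\sigma$. It is $d$-connected, and by construction
$$\gamma\widetilde Z_\sigma\cap\widetilde Z_{\sigma'}\ne\emptyset\iff\sigma=\sigma'\text{ and }\gamma\in\langle t_\sigma\rangle.\tag{4}$$

Choose logarithms of the operators by which $t=t_\sigma$ acts on $\mathbb C^\ell$ and $\mathcal V$, each a polynomial in its operator. They define a real flow $t^s$ of biholomorphisms of $Y^3\times Y'$ with $t^1=t$. The logarithms preserve all $t$-invariant subspaces, so the flow preserves $\widetilde Z_\sigma$.

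The flow also preserves the open neighbourhood $\bigcap_{0\le s\le1}t^s(\Omega_\Gamma\times Y')$ of $\widetilde Z_\sigma$. It therefore induces a circle action near the compact submanifold $\widetilde Z_\sigma/\langle t\rangle$ of $(\Omega_\Gamma\times Y')/\langle t\rangle$.

The flow has no compact orbit in $\widetilde Z_\sigma$, because $\langle t\rangle$ acts properly. So the circle acts freely on $\widetilde Z_\sigma/\langle t\rangle$. The quotient is $\widetilde Z_\sigma/\mathbb R\simeq\widetilde Z_\sigma$, which is $d$-connected.

### 6.4. Conclusion

Given $K$, take $H$ and $g_i=\gamma_it_{\sigma_i}\gamma_i^{-1}$ from Proposition 3. By Lemma 5,
$$X_0=(\Omega_H\times Y')/H$$
is a compact complex manifold with $d$-connected universal cover. Its dimension $n_0=3\dim Y+\dim Y'$ depends only on $d$.

By (4), each $Z_i=\gamma_i\widetilde Z_{\sigma_i}/\langle g_i\rangle$ embeds in $X_0$. If $Z_i$ met $Z_j$ for $i\ne j$, then (4) would make $g_i$ and $g_j$ conjugate in $H$. So the $Z_i$ are disjoint. Their codimension is at least $2\dim Y>d$.

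The local biholomorphism $(\Omega_\Gamma\times Y')/\langle g_i\rangle\to X_0$ is injective on the compact set $Z_i$, hence on a neighbourhood of it. So the circle action of §6.3, transported by $\gamma_i$, is defined near $Z_i$ in $X_0$.

Apply Lemma 4 along each $Z_i$. We obtain a compact complex $n_0$-fold $X$ with the open cover
$$X=\Big(X_0\setminus\bigcup_iZ_i\Big)\cup\bigcup_iU_i',\qquad U_i'=(U_i\setminus Z_i)\cup D_i,$$
where the $U_i'$ are pairwise disjoint. The pieces have the following properties.

- The classifying map $X_0\setminus\bigcup Z_i\to BH$ is $d$-connected, by general position.
- The overlap $U_i\setminus Z_i$ is homotopy equivalent to a bundle over $Z_i$ whose fibre is a sphere of dimension greater than $d$. On it, the classifying map factors up to homotopy through a $d$-connected map to the circle $B\langle g_i\rangle$.
- The space $U_i'\simeq D_i$ is a bundle of such spheres over the $d$-connected space $Z_i/S^1$. Hence it is $d$-connected.

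These maps induce a map of homotopy pushouts
$$X\longrightarrow BH\cup_{g_1}D^2\cup\dots\cup_{g_r}D^2.$$
It is $d$-connected because it is $d$-connected on each piece and each overlap. Composing with the map of Proposition 3 gives a $d$-connected map $X\to K$.

Finally, multiply $X$ by the Calabi–Eckmann manifolds $S^{2a+1}\times S^{2d+1}$ with $a\ge d$. This gives examples in every dimension $n\ge n(d):=n_0+2d+1$. ∎

## References

[A] I. Agol, *The virtual Haken conjecture*, Doc. Math. 18 (2013).

[AGM] I. Agol, D. Groves, J. Manning, *An alternate proof of Wise's malnormal special quotient theorem*, Forum Math. Pi 4 (2016).

[BDH] G. Baumslag, E. Dyer, A. Heller, *The topology of discrete groups*, J. Pure Appl. Algebra 16 (1980).

[BM] F. Bosio, L. Meersseman, *Real quadrics in $\mathbb C^n$, complex manifolds and convex polytopes*, Acta Math. 197 (2006).

[BMP] I. Biswas, M. Mj, D. Pancholi, *Homotopical height*, arXiv:1302.0607.

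[Bo] B. Bowditch, *Relatively hyperbolic groups*, Internat. J. Algebra Comput. 22 (2012).

[BPS] J. Bochi, R. Potrie, A. Sambarino, *Anosov representations and dominated splittings*, J. Eur. Math. Soc. 21 (2019).

[CE] E. Calabi, B. Eckmann, *A class of compact, complex manifolds which are not algebraic*, Ann. of Math. 58 (1953).

[Da] F. Dahmani, *Combination of convergence groups*, Geom. Topol. 7 (2003).

[DFWZ] S. Douba, B. Fléchelles, T. Weisman, F. Zhu, *Cubulated hyperbolic groups admit Anosov representations*, arXiv:2309.03695.

[DS] D. Dumas, A. Sanders, *Geometry of compact complex manifolds associated to generalized quasi-Fuchsian representations*, arXiv:1704.01091.

[GKW] B. Guo, Y. Kusakabe, P.-C. Wang, *Oka realizations, fundamental groups, and holomorphic cofibrations*, arXiv:2610.17044.

[GW] O. Guichard, A. Wienhard, *Anosov representations: domains of discontinuity and applications*, Invent. Math. 190 (2012).

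[H] A. Haefliger, *Deformations of transversely holomorphic flows on spheres and deformations of Hopf manifolds*, Compositio Math. 55 (1985).

[HW] F. Haglund, D. Wise, *Special cube complexes*, Geom. Funct. Anal. 17 (2008).

[IK] H. Ishida, H. Kasuya, *Double-sided torus actions and complex geometry on $SU(3)$*, arXiv preprint (2021).

[JS] T. Januszkiewicz, J. Świątkowski, *Simplicial nonpositive curvature*, Publ. Math. IHÉS 104 (2006).

[KLP] M. Kapovich, B. Leeb, J. Porti, *Dynamics on flag manifolds: domains of proper discontinuity and cocompactness*, Geom. Topol. 22 (2018).

[KT] D. Kan, W. Thurston, *Every connected space has the homology of a $K(\pi,1)$*, Topology 15 (1976).

[L] E. Lerman, *Symplectic cuts*, Math. Res. Lett. 2 (1995).

[M] C. R. F. Maunder, *A short proof of a theorem of Kan and Thurston*, Bull. London Math. Soc. 13 (1981).

[N] M. Nakaoka, *Decomposition theorem for homology groups of symmetric groups*, Ann. of Math. 71 (1960).

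[O1] D. Osin, *Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems*, Mem. Amer. Math. Soc. 179 (2006).

[O2] D. Osin, *Peripheral fillings of relatively hyperbolic groups*, Invent. Math. 167 (2007).

[PP] D. Panov, A. Petrunin, *Telescopic actions*, Geom. Funct. Anal. 22 (2012).

[PS] N. Petrosyan, B. Sun, *$L^2$-Betti numbers of Dehn fillings*, arXiv:2412.16090.

[St] J. Stelzig, *Differential forms and invariants of complex manifolds*, arXiv:2503.05983.

[Su] B. Sun, *Cohomology of group theoretic Dehn fillings I: Cohen–Lyndon type theorems*, J. Algebra 542 (2020).

[T] C. H. Taubes, *The existence of anti-self-dual conformal structures*, J. Differential Geom. 36 (1992).

[W1] D. Wise, *Cubulating small cancellation groups*, Geom. Funct. Anal. 14 (2004).

[W2] D. Wise, *The structure of groups with a quasiconvex hierarchy*, Ann. of Math. Studies 209 (2021).
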